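\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Fb}{\bar{\mathcal F}}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\qq}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\loc}{{\rm loc}}
\newcommand{\data}{\textnormal{\texttt{data}}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[The full range in nonuniformly elliptic Schauder theory]{The full range of exponents in\\ nonuniformly elliptic Schauder theory}
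\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J60}
\keywords{Schauder estimates, nonuniform ellipticity, Lavrentiev phenomenon}

\begin{document}

\begin{abstract}
Minimizers of scalar elliptic integrals with $(p,q)$-growth and $\alpha$-H\"older coefficients have locally H\"older continuous gradient if
$q\le p+\alpha\max\{1,\frac{p-1}{n-1}\}$ and $\frac1p-\frac1q\le\frac1{n-1}$.
Equality is allowed in both conditions, neither can be weakened in the class considered, and nothing is assumed on the Lavrentiev gap.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

We determine the exponents for which interior Schauder theory holds for scalar variational integrals with polynomial nonuniform ellipticity. Two models to keep in mind are
\begin{equation}\label{models}
w\mapsto\int_\Omega \mathfrak c(x)G(Dw)\dx
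\qquad\text{and}\qquad
w\mapsto\int_\Omega\big(|Dw|^p+a(x)|Dw|^q\big)\dx .
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is open and bounded, $1<p\le q$, and the coefficients $\mathfrak c\ge1$ and $a\ge0$ are $\alpha$-H\"older continuous. For large $|z|$ the eigenvalues of $\partial_{zz}G(z)$ are only known to lie between $|z|^{p-2}$ and $|z|^{q-2}$, so their ratio may grow like $|z|^{q-p}$. The question is how large $q-p$ can be if minima are to have H\"older continuous gradient.

For general integrands the first positive answer is due to De Filippis \& Mingione \cite{DM23}, who then reached in \cite{DM25} the condition
\begin{equation}\label{old}
\frac qp<1+\frac\alpha n .
\end{equation}
Their theorem applies to minimizers of a relaxed functional, and to those of the original one when the Lavrentiev gap vanishes. The examples in \cite{ELM,FMM} show that the right-hand side of \eqref{old} cannot be replaced by a larger number independent of $p$. Those examples require $p<n<n+\alpha<q$, so they approach \eqref{old} only when $p$ approaches $n$. For general $p$, Balci, Diening \& Surnachev \cite{BDS} produced a Lavrentiev gap for the second functional in \eqref{models}, the double phase functional, whenever the weaker condition
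\begin{equation}\label{G}
q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}
\end{equation}
fails. A second obstruction does not involve coefficients: the examples of Giaquinta \cite{Gia} and Marcellini \cite{Mar} show that minima can be unbounded unless
\begin{equation}\label{B}
\frac1p-\frac1q\le\frac1{n-1}.
\end{equation}
Hirsch \& Sch\"affner \cite{HS} proved local boundedness under \eqref{B}. We show that there is no further obstruction: \eqref{G} and \eqref{B} imply the Schauder theory.

To our knowledge, beyond \eqref{old} gradient bounds with merely H\"older coefficients were available only under additional structure. Bounded minima of the double phase functional are regular for $q\le p+\alpha$ \cite{CM,BCM}; see \cite{HO23} for quasi-isotropic integrands and \cite{DDP} for double phase problems with nearly linear growth. For $p>n$, H\"ast\"o \& Ok \cite{HO26} have recently excluded the Lavrentiev gap under \eqref{G} for integrands of the form $F(x,|z|)$. They also obtained gradient regularity for the double phase functional when \eqref{G} is strict. The double phase integrand has a bounded pointwise ellipticity ratio, and its theory does not cover the first model in \eqref{models}. Results for Sobolev coefficients can be found in \cite{EP,EMMP}.

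\subsection{Results}
Fix $n\ge2$, $1<p\le q$, $\alpha\in(0,1]$ and $0\le\mu\le1\le L$. Put $H_\mu(z):=|z|^2+\mu^2$ and $\bar q:=\max\{q,2\}$. We study
\[
\F(w,\Omega):=\int_\Omega F(x,Dw)\dx ,
\]
where $F\colon\Omega\times\R^n\to\R$ is a Carath\'eodory function such that
\begin{equation}\label{ass}
\begin{cases}
\,F(x,\cdot)\in C^2(\R^n\setminus\{0\})\cap C^1(\R^n)\\[1mm]
\,H_\mu(z)^{p/2}\le F(x,z)\le L\big[H_\mu(z)^{q/2}+H_\mu(z)^{p/2}\big]\\[1mm]
\,H_\mu(z)^{(p-2)/2}|\xi|^2\le\partial_{zz}F(x,z)\xi\cdot\xi\\[1mm]
\,|\partial_{zz}F(x,z)|\le L\big[H_\mu(z)^{(\bar q-2)/2}+H_\mu(z)^{(p-2)/2}\big]\\[1mm]
\,|\partial_zF(x_1,z)-\partial_zF(x_2,z)|\le L|x_1-x_2|^\alpha\big[H_\mu(z)^{(q-1)/2}+H_\mu(z)^{(p-1)/2}\big]
\end{cases}
\end{equation}
for $x,x_1,x_2\in\Omega$ and $z,\xi\in\R^n$, with $z\ne0$ where second derivatives appear. The hypotheses of \cite{DM25} are the same, with $q$ in place of $\bar q$. They coincide with \eqref{ass} if $q\ge2$, and they imply \eqref{ass}, with $2L$ in place of $L$, if $q<2$.

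Following \cite{DM25}, we also consider the Lebesgue-Serrin-Marcellini relaxation on balls $B\Subset\Omega$,
\[
\Fb(w,B):=\inf\Big\{\liminf_j\F(w_j,B)\colon\ w_j\in W^{1,q}(B),\ w_j\rightharpoonup w\text{ in }W^{1,p}(B)\Big\}.
\]

\begin{definition}
Let $u\in W^{1,p}_\loc(\Omega)$. We call $u$ a minimizer of $\F$ if $\F(u,B)<\infty$ and $\F(u,B)\le\F(w,B)$ for all balls $B\Subset\Omega$ and all $w\in u+W^{1,1}_0(B)$. Minimizers of $\Fb$ are defined in the same way, with competitors $w\in u+W^{1,p}_0(B)$.
\end{definition}

\begin{theorem}\label{main}
Assume \eqref{G}, \eqref{B} and \eqref{ass}. Then $\F$ and $\Fb$ have the same minimizers, and each minimizer $u$ has the following properties.
\begin{itemize}
\item \textnormal{(Degenerate Schauder)} $Du$ is locally H\"older continuous in $\Omega$.
\item \textnormal{(Schauder)} If $\mu>0$, $\alpha<1$ and $\partial_{zz}F$ is continuous, then $u\in C^{1,\alpha}_\loc(\Omega)$.
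\item If the inequalities \eqref{G} and \eqref{B} are strict, then
\begin{equation}\label{poly}
\|Du\|_{L^\infty(B_{\rr/2})}\le c\big(\rr^{-n}\F(u,B_\rr)+1\big)^{b}
\end{equation}
for every ball $B_\rr\Subset\Omega$ with $\rr\le1$, where $c$ and $b$ depend only on $n,p,q,\alpha,L$.
\end{itemize}
\end{theorem}

Under \eqref{old} both \eqref{G} and \eqref{B} are strict. The limiting case $q/p=1+\alpha/n$, left open in \cite{DM25}, is covered for every $p$. For $p\ne n$ the new range is larger still. For instance, if $p=2$, $\alpha=1$ and $n\le7$, the bound $q<2+2/n$ becomes $q\le3$. The theorem also includes the endpoint of \eqref{G}, which is not part of the double phase regularity result of \cite{HO26}. Note that \eqref{B} follows from \eqref{G} when $p\ge n-1$ or $n\le3$.

The next statement adapts the examples of \cite{BDS} and \cite{Gia,Mar} to our setting.

\begin{theorem}\label{sharp}
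Let $\Omega=(-4,4)^n$ and $\mu=0$.
\begin{itemize}
\item If \eqref{G} fails, there is a double phase integrand satisfying \eqref{ass} for which $\F$ has a bounded minimizer that is not locally Lipschitz.
\item If \eqref{B} fails, there is an autonomous integrand satisfying \eqref{ass} for which $\F$ has a minimizer that is not locally bounded.
\end{itemize}
\end{theorem}

\begin{corollary}\label{iff}
Fix $n,p,q,\alpha$. All minimizers of all functionals $\F$ satisfying \eqref{ass} have locally H\"older continuous gradient if and only if \eqref{G} and \eqref{B} hold.
\end{corollary}

See Remark \ref{last} for the role of $\bar q$ in the ``only if'' part.

\subsection{A road map}
We use neither fractional De Giorgi iterations nor estimates for frozen nonuniformly elliptic problems. Set
\[
\delta:=q-p,\qquad\theta:=\frac{(p-n)_+}{p-1},\qquad\text{so that}\qquad\eqref{G}\iff\delta(1-\theta)\le\alpha .
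\]
The a priori estimates come in three steps.
\begin{itemize}
\item \emph{Comparing two scales} (Proposition \ref{lip}). For a unit vector $e$, the difference quotients $w_r(x):=[u(x+re)-u(x)]/r$ satisfy
\begin{equation}\label{half}
w_{2r}(x)=\tfrac12\big[w_r(x)+w_r(x+re)\big].
\end{equation}
Hence the set where $w_r$ exceeds $\sup w_{2r}$ is disjoint from its translate by $re$. On this set we have a Poincar\'e inequality with constant $r$, which offsets the lack of differentiability of the coefficients. It follows that $C^{0,\gamma}$-bounds imply Lipschitz bounds when $\delta(1-\gamma)<\alpha$. Identity \eqref{half} also underlies the second-difference embeddings used in \cite{DM25}. The way we use it is closer in spirit to the Ishii-Lions method \cite{IL}.
\item \emph{Small solutions at the critical gap} (Proposition \ref{epsreg}). The first step loses a logarithm, so it fails when $\delta(1-\theta)=\alpha$. An integrated version has no such loss. It gives a Lipschitz bound for any solution that is the sum of a Lipschitz function and a function with small $C^{0,\theta}$-seminorm. The smallness threshold depends neither on the Lipschitz part nor on the size of the ball.
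\item \emph{A continuity method} (Proposition \ref{cont}). We join the given solution to a Lipschitz one by moving the boundary values. The resulting path of solutions has a controlled modulus of continuity in $C^{0,\theta}$. The second step then carries the Lipschitz bound along the path in finitely many moves.
\end{itemize}

\subsection{Locally bounded minima}
Condition \eqref{B} serves only to make minima locally bounded.

\begin{theorem}\label{bounded}
Assume \eqref{G} and \eqref{ass}. Then $\F$ and $\Fb$ have the same minimizers, and the first two points of Theorem \ref{main} hold for every locally bounded minimizer $u$. If $B_\rr\Subset\Omega$, $\rr\le1$, and $\osc_{B_\rr}u\le T\rr$ with $T\ge1$, then
\begin{equation}\label{oscest}
\|Du\|_{L^\infty(B_{\rr/2})}\le C(n,p,q,\alpha,L,T).
\end{equation}
If \eqref{G} is strict, one can take $C=cT^b$ with $c,b$ depending only on $n,p,q,\alpha,L$.
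\end{theorem}

For $p\le n$ the condition is $q\le p+\alpha$. In this case \cite[Theorem 2]{DM25} gives $Du\in L^{\qq}_\loc$ for all finite $\qq$, for bounded relaxed minimizers, when $q<p+\alpha\min\{1,p/2\}$.

\section{Preliminaries}

\subsection{Notation}
We write $\data:=(n,p,q,\alpha,L)$ and $q':=q/(q-1)$. The letters $c\ge1$ and $b\ge1$ stand for constants and exponents that may change from line to line. Unless otherwise stated they depend only on $\data$. Balls appearing together are concentric. We set $\tau_hf(x):=f(x+h)-f(x)$ and
\[
[f]_{\gamma;B}:=\sup_{x\ne y\in B}\frac{|f(x)-f(y)|}{|x-y|^\gamma},\qquad0\le\gamma\le1,
\]
so that $[f]_{0;B}=\osc_Bf$. With $A:=\partial_zF$, a \emph{solution} is a distributional solution of
\begin{equation}\label{EL}
\diver A(x,Du)=0 .
\end{equation}
\emph{Rescaling} $B_R(x_0)$ to $B_1$ means passing to $u(x_0+Rx)/R$ and $F(x_0+Rx,z)$. For $R\le1$ this preserves \eqref{ass}.

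\subsection{Normalizations and structure inequalities}\label{norm}
If $q=p$ we may increase $q$ slightly, keeping \eqref{G} and \eqref{B} strict. Thus we assume $\delta>0$. As in \cite[Section 2.3]{DM25}, we replace $F$ by $F(x,z)-F(x,0)+L(\mu^p+\mu^q)$. This changes $\F(\cdot,B)$ and $\Fb(\cdot,B)$ by the same constant, which is at most $2L|B|$. It preserves \eqref{ass} with $2L$ in place of $L$. \emph{In Sections 2--7 we therefore assume that $F(x,0)$ does not depend on $x$.}

Define
\[
d:=\max\{p,2\},\qquad m:=\begin{cases}1&\text{if }q\le2\\ \min\{p,2\}&\text{if }q>2.\end{cases}
\]
Then $\alpha\le m\le q$. Since $\delta<1$ if $q\le2$, and $m>1$ if $q>2$, condition \eqref{G} implies
\begin{equation}\label{room}
\delta(1-\theta)<m .
\end{equation}
Assumptions \eqref{ass} give
\begin{align}
&|z|^p\le F(x,z)\le c(1+|z|)^q,\qquad|A(x,z)|\le c(1+|z|)^{q-1},\label{S1}\\
&(1+|z_1|+|z_2|)^{p-d}|z_1-z_2|^d\le c\,(A(x,z_1)-A(x,z_2))\cdot(z_1-z_2),\label{S2}\\
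&|F(x_1,z)-F(x_2,z)|+(1+|z|)|A(x_1,z)-A(x_2,z)|\le c|x_1-x_2|^\alpha(1+|z|)^q,\label{S3}\\
&|A(x,z_1)-A(x,z_2)|\le c(1+|z_1|+|z_2|)^{q-m}|z_1-z_2|^{m-1},\label{S4}\\
&c^{-1}|A(x,z)|^{q'}\le A(x,z)\cdot z+c .\label{S5}
\end{align}
Indeed, the bound on $A$ in \eqref{S1} follows from convexity and the bound on $F$. It gives \eqref{S4} for $q\le2$. Inequality \eqref{S2}, and \eqref{S4} for $q>2$, follow from \eqref{ass}$_{3,4}$ and the elementary equivalence
\[
\int_0^1H_\mu(z_2+t(z_1-z_2))^{s/2}\,{\rm d}t\approx_s(\mu+|z_1|+|z_2|)^s,\qquad s>-1 .
\]
Inequality \eqref{S3} follows from \eqref{ass}$_5$ and the normalization. Finally, convexity gives $A(x,z)\cdot y\le A(x,z)\cdot z+c(1+|y|^q)$ for all $y\in\R^n$, and optimizing in $y$ yields \eqref{S5}.

\subsection{Basic tools}
We use the following form of \cite[Lemma 6.1]{Giu}.

\begin{lemma}\label{iter}
Let $Z\colon[R_1,R_2]\to[0,\infty)$ be bounded. If $Z(\rr_1)\le Z(\rr_2)/2+K(\rr_2-\rr_1)^{-b}$ whenever $R_1\le\rr_1<\rr_2\le R_2$, then $Z(R_1)\le c(b)K(R_2-R_1)^{-b}$.
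\end{lemma}

In the next inequality the vector $\xi$ will come from a cut-off function.

\begin{lemma}\label{point}
If $x_1,x_2\in\Omega$, $z_1,z_2,\xi\in\R^n$ and $N\ge1+|z_1|+|z_2|$, then
\begin{align*}
&(A(x_1,z_1)-A(x_2,z_2))\cdot(z_1-z_2+\xi)\\
&\qquad\ge c^{-1}N^{p-d}|z_1-z_2|^d-c|x_1-x_2|^\alpha(N+|\xi|)^q-c(N+|\xi|)^{q-m}|\xi|^m .
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{S3} we may assume $x_1=x_2$, and we drop this variable. Let $P:=(A(z_1)-A(z_2))\cdot(z_1-z_2)$. Using convexity twice,
\[
F(z_2-2\xi)\ge F(z_1)+A(z_1)\cdot(z_2-z_1-2\xi)\ge F(z_2)-P-2A(z_1)\cdot\xi .
\]
Together with \eqref{S4}, this gives
\[
P+2(A(z_1)-A(z_2))\cdot\xi\ge-\big[F(z_2-2\xi)-F(z_2)+2A(z_2)\cdot\xi\big]\ge-c(N+|\xi|)^{q-m}|\xi|^m .
\]
Add $P$ to both sides, divide by $2$ and use \eqref{S2}.
\end{proof}

The exponent $\theta$ enters through Morrey's inequality for truncations. This observation is used by Baroni \cite[Lemma 2.5]{Bar}; see also \cite{HO26}.

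\begin{lemma}\label{level}
Let $p>n$, let $B$ be a ball and $w\in W^{1,p}(B)$. If
\[
\int_{B\cap\{k<w<l\}}|Dw|^p\dx\le\Phi\cdot(l-k)\qquad\text{for all }k<l,
\]
then $[w]_{\theta;B}\le c(n,p)\Phi^{1/(p-1)}$.
\end{lemma}

\begin{proof}
Let $k:=w(x)<w(y)=:l$. Morrey's inequality for $\min\{(w-k)_+,l-k\}$ gives $(l-k)^p\le c|x-y|^{p-n}\Phi\cdot(l-k)$.
\end{proof}

\subsection{Standard integrands}
We call an integrand \emph{standard} if it satisfies \eqref{ass} with both $q$ and $\bar q$ replaced by $p$, and with some constant $L_*$ in place of $L$. For a standard integrand, Dirichlet problems in $W^{1,p}$ are uniquely solvable, and $W^{1,p}$-solutions are the same as minimizers. Two solutions $v,\tilde v\in W^{1,p}(B)$ obey the comparison principle
\begin{equation}\label{comp}
v-\tilde v\in g+W^{1,p}_0(B),\quad|g|\le k\qquad\Longrightarrow\qquad|v-\tilde v|\le k\ \text{ in }B,
\end{equation}
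as one sees by testing with $(\pm(v-\tilde v)-k)_+$. The next lemma is classical \cite{Man,Lie}. It is also the case $p=q$ of \cite[Theorem 1]{DM25}.

\begin{lemma}\label{classical}
Let $v\in W^{1,p}(B_1)$ be a solution for a standard integrand. Then $v\in C^1(B_1)$ and $\|Dv\|_{C^{0,\beta}(B_{1/2})}\le C$. Here $\beta>0$ and $C$ depend only on $n,p,\alpha,L_*$ and an upper bound for $\|Dv\|_{L^p(B_1)}$. If $\mu>0$, $\alpha<1$ and $\partial_{zz}F$ is continuous, then $v\in C^{1,\alpha}_\loc(B_1)$.
\end{lemma}

\begin{lemma}\label{trunc}
For every $j\ge1$ there is a standard integrand $F_j$, with $L_*=L_*(\data,j)$, such that
\[
F_j(x,z)=F(x,z),\quad\partial_zF_j(x,z)=A(x,z)\qquad\text{for }|z|\le j .
\]
Moreover, $F_j$ satisfies \eqref{ass} with $L$ replaced by a constant independent of $j$ and depending only on $\data$. If $\partial_{zz}F$ is continuous, so is $\partial_{zz}F_j$.
\end{lemma}

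\begin{proof}
Take $\zeta\in C_0^\infty(B_3;[0,1])$ with $\zeta=1$ on $B_2$. Take a smooth convex $G_0\ge0$ that vanishes on $B_1$, with $|D^kG_0(z)|\le c|z|^{p-k}$ for $k=0,1,2$, and with $G_0(z)\ge|z|^p$ and $D^2G_0(z)\ge|z|^{p-2}\,{\rm Id}$ for $|z|\ge2$. (A radial $G_0$ is obtained by integrating twice a large multiple of $t^{p-2}$, cut off to vanish for $t\le1$.) Set
\[
F_j(x,z):=\zeta(z/j)F(x,z)+\kappa j^qG_0(z/j).
\]
For $|z|\le2j$ we have added a non-negative convex function to $F$, so the lower bounds in \eqref{ass} persist. The terms of $\partial_{zz}F_j$ that contain derivatives of $\zeta$ are supported in $\{2j\le|z|\le3j\}$, and by \eqref{S1} they are bounded by $cj^{\delta}|z|^{p-2}$. Therefore, for $|z|\ge2j$,
\[
F_j(x,z)\ge\kappa j^\delta|z|^p,\qquad\partial_{zz}F_j(x,z)\ge(\kappa-c)j^\delta|z|^{p-2}\,{\rm Id}.
\]
The lower bounds follow for $\kappa=\kappa(\data)$ large. The upper bounds and \eqref{ass}$_5$ hold uniformly in $j$ by \eqref{S1}, \eqref{S3} and the inequality $j^\delta\le|z|^\delta$, valid where $F_j\ne F$. Finally, $F_j$ is standard because $F_j=\kappa j^qG_0(z/j)$ for $|z|\ge3j$.
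\end{proof}

If $\mu>0$, constants need not solve \eqref{EL}. The next lemma provides a substitute.

\begin{lemma}\label{ref}
There is $R_0=R_0(\data)\in(0,1/8]$ with the following property. If $B_{2R_0}(x_0)\subset\Omega$, then \eqref{EL} has a solution $v_0\in C^1(B_{R_0}(x_0))$ with $|Dv_0|\le1$ and $v_0(x_0)=0$. This function is also a solution for every $F_j$.
\end{lemma}

\begin{proof}
Let $R\le1/8$ and rescale $B_{2R}(x_0)$ to $B_1$. Let $v\in W^{1,p}_0(B_1)$ be the solution for the rescaled $F_1$. Comparing its energy with that of $0$ gives $\|Dv\|_{L^p(B_1)}\le c$. By Lemma \ref{classical}, $\|Dv\|_{C^{0,\beta}(B_{1/2})}\le c$ with $\beta=\beta(\data)$. Testing with $v$ and using \eqref{S2} and \eqref{S3},
\[
\int_{B_1}(1+|Dv|)^{p-d}|Dv|^d\dx\le c\int_{B_1}\big(A(x_0,0)-A(x_0+2Rx,0)\big)\cdot Dv\dx\le cR^\alpha .
\]
In view of the H\"older bound, this forces $|Dv|\le1$ in $B_{1/2}$ if $R=R_0(\data)$ is small. Scale back and add a constant.
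\end{proof}

\section{The Lebesgue-Serrin-Marcellini relaxation}

Here we show that \eqref{G} rules out the Lavrentiev gap. The reduction to bounded functions for $p\le n$ is as in \cite{BGS}. For $p>n$ we use the flattening idea of H\"ast\"o \& Ok \cite{HO26}. Related results for anisotropic integrands are in \cite{BoCM}. Since $F$ need be neither radial nor doubling, we give the proof.

\begin{proposition}\label{nogap}
Assume \eqref{G} and \eqref{ass}. Let $B\Subset B'\Subset\Omega$ be balls, and let $w\in W^{1,p}(B')$ satisfy $\F(w,B')<\infty$. Then there are $g_i\in C^\infty(\bar B)$ such that
\[
g_i\to w\ \text{ in }W^{1,p}(B),\qquad\F(g_i,B)\to\F(w,B),\qquad\|g_i\|_{L^\infty(B)}\le\|w\|_{L^\infty(B')} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to $[w]_{\theta;B'}<\infty$.} We define Borel sets $I_k$ increasing to $\R$. If $p\le n$, take $I_k:=[-k,k]$. If $p>n$, consider the finite measure $I\mapsto\int_{B'\cap\{w\in I\}}|Dw|^p\dx$ on $\R$. It is absolutely continuous, because $Dw=0$ a.e.\ on the preimage of a null set. Let $\omega$ be an everywhere finite Borel density, and take $I_k:=\{\omega\le k\}$.

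In both cases put $f_k(t):=\int_0^t\mathbf 1_{I_k}$ and $w_k:=f_k(w)$. Then $|w_k|\le|w|$ and $Dw_k=\mathbf 1_{I_k}(w)Dw$. By dominated convergence, $w_k\to w$ in $W^{1,p}(B')$ and $F(\cdot,Dw_k)\to F(\cdot,Dw)$ in $L^1(B')$. If $p\le n$, then $w_k$ is bounded. If $p>n$, then for $l_1<l_2$
\[
\int_{B'\cap\{l_1<w_k<l_2\}}|Dw_k|^p\dx=\int_{\{l_1<f_k<l_2\}}\mathbf 1_{I_k}\,\omega\,{\rm d}t\le k\int_{\{l_1<f_k<l_2\}}f_k'\,{\rm d}t\le k(l_2-l_1),
\]
and Lemma \ref{level} applies. Thus $[w_k]_{\theta;B'}<\infty$ in both cases. By a diagonal argument it suffices to treat $w_k$.

\emph{Step 2: Mollification.} Let $[w]_{\theta;B'}<\infty$. Denote by $(\cdot)_\eps$ a standard mollification, and by $C$ constants that may depend on $w$. Fix $x\in B$ and put $z:=(Dw)_\eps(x)$. Then $|z|\le C\eps^{\theta-1}$, so \eqref{G} gives $\eps^\alpha(1+|z|)^\delta\le C$. For $|y-x|<\eps$, convexity and \eqref{S3} yield
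\begin{align*}
F(y,Dw(y))&\ge F(y,z)+A(y,z)\cdot(Dw(y)-z)\\
&\ge F(x,z)+A(x,z)\cdot(Dw(y)-z)-C(1+|z|)^{p-1}(1+|z|+|Dw(y)|).
\end{align*}
When we average in $y$ against the mollifier, the linear term disappears. By Jensen's inequality,
\[
F(\cdot,(Dw)_\eps)\le\big(F(\cdot,Dw)+C(1+|Dw|)^p\big)_\eps\qquad\text{in }B .
\]
The right-hand side converges in $L^1(B)$, and the left-hand side tends to $F(\cdot,Dw)$ a.e. Vitali's theorem gives $\F((w)_\eps,B)\to\F(w,B)$.
\end{proof}

\begin{corollary}\label{same}
Under \eqref{G} and \eqref{ass}, the functionals $\F$ and $\Fb$ have the same minimizers.
\end{corollary}

\begin{proof}
Weak lower semicontinuity gives $\F\le\Fb$. So a minimizer $u$ of either functional has locally finite $\F$-energy. Let $w\in u+W^{1,1}_0(B)$ satisfy $\F(w,B)<\infty$. Then $w\in u+W^{1,p}_0(B)$, and its extension by $u$ has finite energy on a larger ball. Proposition \ref{nogap} gives $\Fb(w,B)=\F(w,B)$. The two minimization problems thus have the same finite energy competitors, with the same energies.
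\end{proof}

\section{$C^{0,1}$-estimates below the critical gap}

In this section and the next, $u$ is a $C^1$-solution, $e$ is a unit vector, $h:=re$, and $w_r:=\tau_hu/r$. Subtracting \eqref{EL} from its translate, we get
\begin{equation}\label{diffeq}
\int\big(A(x+h,Du(x+h))-A(x,Du(x))\big)\cdot D\varphi\dx=0
\end{equation}
whenever $\varphi$ is Lipschitz and both $\varphi$ and $\varphi(\cdot-h)$ are compactly supported in the domain of $u$.

The condition $\delta(1-\gamma)<\alpha$ below was introduced in \cite{BCM} for double phase problems. See \cite{DM21} for higher integrability of a priori H\"older continuous minima of general functionals.

\begin{proposition}\label{lip}
Assume \eqref{ass}, and let $\gamma\in[0,1)$ satisfy $\delta(1-\gamma)<\alpha$. Let $u\in C^1(B_R)$, $R\le1$, be a solution with $[u]_{\gamma;B_R}\le K$, where $K\ge1$. Then
\[
\|Du\|_{L^\infty(B_{R/2})}\le c\,(K/R)^b,
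\]
with $c,b$ depending only on $\data$ and $\gamma$.
\end{proposition}

\begin{proof}
By rescaling we may assume $R=1$. Let $1/2\le\rr_1<\rr_2\le3/4$, and set
\[
\ell:=\rr_2-\rr_1,\qquad M:=1+\|Du\|_{L^\infty(B_{\rr_2})},\qquad\psi(x):=\frac{4M}{\ell}(|x|-\rr_1)_+,\qquad B':=B_{\rr_1+\ell/2}.
\]
For $0<r\le\ell/4$ we have $|w_r|<M$ in $B'$. Define
\[
S(r):=\sup_{B'}\,(w_r-\psi)_+,\qquad\Gamma(r):=M\big[M^\delta(r/\ell)^\alpha\big]^{1/d}\ge\frac{Mr}\ell .
\]
We claim that
\begin{equation}\label{recur}
S(r)\le S(2r)+c\,\Gamma(r)\log(1/r)\qquad\text{for }0<r\le\ell/8 .
\end{equation}

\emph{Step 1: A Poincar\'e inequality at scale $r$.} Let
\[
v:=\big(w_r-\psi-S(2r)-4Mr/\ell\big)_+\qquad\text{in }B'.
\]
Since $\psi\ge M$ outside $B_{\rr_1+\ell/4}$, the function $v$ vanishes there, and we extend it by zero to $\R^n$. Then $0\le v\le M$ and $|Dv|\le3M/r$. If $v(x)$ and $v(x+h)$ were both positive, \eqref{half} would give
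\[
w_{2r}(x)>\tfrac12[\psi(x)+\psi(x+h)]+S(2r)+4Mr/\ell\ge\psi(x)+S(2r),
\]
contrary to the definition of $S(2r)$. Hence $(v-k)_+\le|\tau_h(v-k)_+|$ everywhere, for every $k\ge0$. Writing $E_k:=\{v>k\}$, we deduce
\begin{equation}\label{poinc}
f(k):=\int_{\R^n}(v-k)_+\dx\le r\int_{E_k}|Dv|\dx\le\int_{E_k}|\tau_hDu|\dx+\frac{4Mr}\ell|E_k| .
\end{equation}

\emph{Step 2: Proof of \eqref{recur}.} Take $\varphi:=r(v-k)_+$ in \eqref{diffeq}. Its gradient is $\tau_hDu-rD\psi$ on $E_k$ and zero elsewhere. Apply Lemma \ref{point} with $N=2M$ and $\xi=-rD\psi$, noting that $|\xi|\le4Mr/\ell\le M$. As $m\ge\alpha$, we get
\[
M^{p-d}\int_{E_k}|\tau_hDu|^d\dx\le cM^q\big[r^\alpha+(r/\ell)^m\big]|E_k|\le cM^q(r/\ell)^\alpha|E_k| .
\]
By H\"older's inequality and \eqref{poinc}, there is $c_*=c_*(\data)$ such that
\[
f(k)\le c_*\Gamma(r)|E_k|=-c_*\Gamma(r)f'(k)\qquad\text{for a.e. }k>0 .
\]
Therefore $f(k)\le cM\exp(-k/(c_*\Gamma(r)))$. Let $\bar v:=\max v$. If $\bar v>k$, then $v-k\ge(\bar v-k)/2$ on a ball of radius $(\bar v-k)r/(6M)$. Thus
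\[
(\bar v-k)_+^{n+1}\le c(M/r)^nf(k)\le cM^{n+1}r^{-n}\exp\big(-k/(c_*\Gamma(r))\big).
\]
The choice $k:=(2n+1)c_*\Gamma(r)\log(1/r)$ gives $\bar v\le k+cMr$. Since $S(r)\le S(2r)+4Mr/\ell+\bar v$, inequality \eqref{recur} follows.

\emph{Step 3: Summation.} Fix $\beta$ with $\delta(1-\gamma)<\beta<\alpha$. Then $\Gamma(r)\log(1/r)\le cM[M^\delta r^\beta/\ell]^{1/d}$. Let $r_0\le\ell/4$, and sum \eqref{recur} over $r=2^{-i}r_0$, $i\ge1$. Since $w_r\to\partial_eu$ as $r\to0$, and $S(r_0)\le Kr_0^{\gamma-1}$, we obtain
\[
\sup_{B_{\rr_1}}\partial_eu\le Kr_0^{\gamma-1}+cM\big[M^\delta r_0^\beta/\ell\big]^{1/d}.
\]
Choose $r_0:=(\eps\ell M^{-\delta})^{1/\beta}$, with $\eps=\eps(\data,\gamma)\in(0,1/4]$ so small that the last term is at most $M/4$. As $\delta(1-\gamma)<\beta$, Young's inequality gives
\[
Kr_0^{\gamma-1}=K(\eps\ell)^{-(1-\gamma)/\beta}M^{\delta(1-\gamma)/\beta}\le M/4+c(K/\ell)^b .
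\]
The direction $e$ is arbitrary, so
\[
\|Du\|_{L^\infty(B_{\rr_1})}\le\tfrac12\|Du\|_{L^\infty(B_{\rr_2})}+c(K/\ell)^b .
\]
Lemma \ref{iter} completes the proof.
\end{proof}

\section{Gradient higher integrability at the critical gap}

\begin{proposition}\label{epsreg}
Assume \eqref{G} and \eqref{ass}. There is $\eps_0=\eps_0(\data)\in(0,1/2]$ with the following property. If $R\le1\le K$ and $u\in C^1(B_R)$ is a solution with
\begin{equation}\label{small}
|u(x)-u(y)|\le\eps_0|x-y|^\theta+K|x-y|\qquad\text{for all }x,y\in B_R,
\end{equation}
then $\|Du\|_{L^\infty(B_{R/4})}\le c\,(K/R)^b$.
\end{proposition}

\begin{proof}
Let $R/2\le\rr_1<\rr_2\le3R/4$. Set $\ell:=\rr_2-\rr_1$, $B':=B_{\rr_1+\ell/4}$, $B'':=B_{\rr_1+\ell/2}$ and
\[
Q:=1+|Du|,\qquad Y(\lambda):=\int_{B_{\rr_2}\cap\{Q>\lambda/6\}}Q^q\dx .
\]
The constants below do not depend on $\eps_0$.

\emph{Step 1: An energy estimate on level sets.} Let $\lambda\ge1$, $0<r\le\ell/4$ and $E:=B''\cap\{w_r>\lambda\}$. We claim that
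\begin{equation}\label{cacc}
\int_{E\cap B'}|\tau_hDu|\dx\le c\big[\lambda^\delta\omega(r)\big]^{1/d}\lambda^{1-q}\,Y(\lambda),\qquad\text{where }\omega(r):=r^\alpha+(r/\ell)^m .
\end{equation}
For $x\in B''$ put $N(x):=Q(x)+Q(x+h)+\int_0^1Q(x+th)\,{\rm d}t$. Then $N\ge|w_r|$, so $N>\lambda$ on $E$. The function $N/3$ is an average of translates of $Q$. Hence Jensen's inequality gives
\begin{equation}\label{jensen}
\int_EN^q\dx\le6^q\int_{B''}\Big(\frac N3-\frac\lambda6\Big)_+^q\dx\le6^q\int_{B_{\rr_2}}\Big(Q-\frac\lambda6\Big)_+^q\dx\le6^qY(\lambda).
\end{equation}
Take $\eta\in C^1_0(B'';[0,1])$ with $\eta=1$ on $B'$ and $|D\eta|\le c/\ell$. Use $\varphi:=r\eta^q(w_r-\lambda)_+$ in \eqref{diffeq}. On $E\cap\{\eta>0\}$ we have
\[
D\varphi=\eta^q(\tau_hDu+\xi),\qquad\xi:=qr(w_r-\lambda)\frac{D\eta}\eta,\qquad\eta|\xi|\le\frac{cNr}\ell ,
\]
and $D\varphi=0$ a.e.\ elsewhere. Lemma \ref{point} and \eqref{jensen} yield
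\[
\int_{E\cap B'}N^{p-d}|\tau_hDu|^d\dx\le c\,\omega(r)\int_EN^q\dx\le c\,\omega(r)Y(\lambda).
\]
Since $(d-p)/(d-1)<q$ and $N>\lambda$ on $E$, inequality \eqref{jensen} also gives
\[
\int_EN^{\frac{d-p}{d-1}}\dx\le c\lambda^{\frac{d-p}{d-1}-q}\,Y(\lambda).
\]
H\"older's inequality with exponents $d$ and $d/(d-1)$ now proves \eqref{cacc}, because
\[
\frac{d-1}d\Big(\frac{d-p}{d-1}-q\Big)=\frac\delta d+1-q .
\]

\emph{Step 2: Summation over scales.} By \eqref{half}, the value $w_{2r}(x)$ lies between $w_r(x)$ and $w_r(x+h)$. Therefore $(w_r-\lambda)_+\le(w_{2r}-\lambda)_++|\tau_h(w_r-\lambda)_+|$. Integrating, and using $rDw_r=\tau_hDu$, we find
\begin{equation}\label{tele}
\int_{B_{\rr_1}}(w_r-\lambda)_+\dx\le\int_{B_{\rr_1}}(w_{2r}-\lambda)_+\dx+\int_{E\cap B'}|\tau_hDu|\dx .
\end{equation}
By \eqref{room}, the number $\kappa:=m/(1-\theta)-\delta$ is positive. Let
\[
\lambda\ge\lambda_0:=4K\ell^{-\max\{1,m/\kappa\}},\qquad r_0:=(2\eps_0/\lambda)^{1/(1-\theta)} .
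\]
Then $r_0\le1/\lambda\le\ell/4$. By \eqref{small} we have $w_{r_0}\le\lambda/2+K\le\lambda$ in $B_{\rr_1}$. Moreover, \eqref{G} and the choice of $\lambda_0$ give
\[
\lambda^\delta\omega(r_0)\le(2\eps_0)^\alpha\big[\lambda^{\delta-\alpha/(1-\theta)}+\ell^{-m}\lambda^{-\kappa}\big]\le2(2\eps_0)^\alpha .
\]
Sum \eqref{tele} over $r=2^{-i}r_0$, $i\ge1$. Using \eqref{cacc} and $\omega(2^{-i}r_0)\le2^{-i\alpha}\omega(r_0)$, we obtain
\[
\int_{B_{\rr_1}}(\partial_eu-\lambda)_+\dx\le c\,\eps_0^{\alpha/d}\lambda^{1-q}\,Y(\lambda).
\]
At a point where $Q>4n\lambda$, one of the derivatives $\pm\partial_iu$ exceeds $2\lambda$. Consequently,
\begin{equation}\label{goodl}
|B_{\rr_1}\cap\{Q>4n\lambda\}|\le c\,\eps_0^{\alpha/d}\lambda^{-q}\,Y(\lambda)\qquad\text{for all }\lambda\ge\lambda_0 .
\end{equation}

\emph{Step 3: Conclusion.} Fix $\qq=\qq(n,p,q)>q$ such that $\gamma:=1-n/\qq>\theta$. Multiply \eqref{goodl} by $\lambda^{\qq-1}$ and integrate over $(\lambda_0,\infty)$. By Fubini's theorem,
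\[
\int_{B_{\rr_1}}Q^\qq\dx\le c\,\eps_0^{\alpha/d}\int_{B_{\rr_2}}Q^\qq\dx+c\lambda_0^\qq .
\]
We now fix $\eps_0$ so that $c\,\eps_0^{\alpha/d}\le1/2$. Lemma \ref{iter} and Morrey's inequality give
\[
[u]_{\gamma;B_{R/2}}\le c\|Q\|_{L^\qq(B_{R/2})}\le cKR^{-b}.
\]
Since $\delta(1-\gamma)<\delta(1-\theta)\le\alpha$, we conclude by applying Proposition \ref{lip} on $B_{R/2}$.
\end{proof}

\section{A continuity method and proof of Theorem \ref{bounded}}

\subsection{Removing the smallness condition}

\begin{proposition}\label{cont}
Assume \eqref{G}, and let $F$ be a standard integrand that also satisfies \eqref{ass} on $B_1$. Let $v_0,v_1\in W^{1,p}(B_1)$ be solutions such that
\[
|v_0|\le1,\qquad|Dv_0|\le1,\qquad|v_1-v_0|\le T\qquad\text{in }B_1,
\]
where $T\ge1$. Then $|Dv_1|\le K_*$ in $B_{R_*}$. The numbers $K_*$ and $R_*>0$ depend only on $\data$ and $T$, and not on $L_*$. If \eqref{G} is strict, one can take $K_*=cT^b$.
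\end{proposition}

\begin{proof}
For $t\in[0,1]$ let $v_t$ be the solution in $v_0+t(v_1-v_0)+W^{1,p}_0(B_1)$. By Lemma \ref{classical}, $v_t\in C^1(B_1)$. By \eqref{comp},
\begin{equation}\label{contr}
|v_t-v_s|\le T|t-s|,\qquad|v_t|\le2T\qquad\text{for }s,t\in[0,1].
\end{equation}

\emph{Step 1: Continuity of the path.} We claim that, for some $\kappa=\kappa(p,q)>0$,
\begin{equation}\label{path}
[v_t-v_s]_{\theta;B_{1/2}}\le cT^b|t-s|^\kappa .
\end{equation}
For $p\le n$ we have $\theta=0$, and this follows from \eqref{contr}. Let $p>n$, so that $d=p$ and $m=2$. Write $\sigma_t:=A(\cdot,Dv_t)$. In each of the three tests below, $\eta$ is a cut-off function between two consecutive balls of the chain $B_1\supset B_{7/8}\supset B_{3/4}\supset B_{1/2}$.

First test the equation for $v_t$ with $\eta^qv_t$. By \eqref{S5} and \eqref{contr},
\[
\int_{B_1}\eta^q|\sigma_t|^{q'}\dx\le c+cT\int_{B_1}\eta^{q-1}|\sigma_t|\dx .
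\]
Young's inequality gives
\begin{equation}\label{flux}
\|\sigma_t\|_{L^{q'}(B_{7/8})}\le cT^{q-1}.
\end{equation}
Next test $\diver(\sigma_t-\sigma_s)=0$ with $\eta(v_t-v_s)$. By \eqref{S2}, \eqref{contr} and \eqref{flux},
\begin{equation}\label{lp}
\int_{B_{3/4}}|Dv_t-Dv_s|^p\dx\le cT^q|t-s| .
\end{equation}
Taking $s=0$ shows that $\int_{B_{3/4}}|Dv_t|^p\dx\le cT^q$ for all $t$. So, for $\lambda\ge1$, the subset of $B_{3/4}$ where $|Dv_t|+|Dv_s|>\lambda$ has measure at most $cT^q\lambda^{-p}$. We use \eqref{flux} on this set, and \eqref{S4} and \eqref{lp} on its complement. This gives
\[
\int_{B_{3/4}}|\sigma_t-\sigma_s|\dx\le cT^q\big(\lambda^{-p/q}+\lambda^q|t-s|^{1/p}\big)\le cT^q|t-s|^{1/(2q^2)},
\]
where we chose $\lambda:=|t-s|^{-1/(2pq)}$. Finally, put $w:=v_t-v_s$ and test $\diver(\sigma_t-\sigma_s)=0$ with $\eta\min\{(w-k)_+,l-k\}$, where $k<l$. We get
\[
\int_{B_{1/2}\cap\{k<w<l\}}|Dw|^p\dx\le c(l-k)\int_{B_{3/4}}|\sigma_t-\sigma_s|\dx .
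\]
The last two displays and Lemma \ref{level} prove \eqref{path}.

\emph{Step 2: Propagation of the Lipschitz bound.} If \eqref{G} is strict, use \eqref{path} with $t=1$ and $s=0$ to get $[v_1]_{\theta;B_{1/2}}\le cT^b$. Proposition \ref{lip} with $\gamma=\theta$ then gives $|Dv_1|\le cT^b$ in $B_{1/4}$.

In general, choose an integer $k=k(\data,T)$ so large that the right-hand side of \eqref{path} is at most $\eps_0$ when $|t-s|=1/k$. Put $R_i:=4^{-i}/2$, $K_0:=1$ and $K_{i+1}:=c(K_i/R_i)^b$, with $c,b$ from Proposition \ref{epsreg}. We show by induction that
\[
|Dv_{i/k}|\le K_i\quad\text{in }B_{R_i},\qquad i=0,\dots,k .
\]
For $i=0$ this is assumed. If it holds for some $i<k$, then \eqref{path} shows that $v_{(i+1)/k}$ satisfies \eqref{small} in $B_{R_i}$ with $K=K_i$. Proposition \ref{epsreg} gives the assertion for $i+1$. Take $K_*:=K_k$ and $R_*:=R_k$.
\end{proof}

\subsection{Proof of Theorem \ref{bounded}}
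The first assertion is Corollary \ref{same}. Let $u$ be a locally bounded minimizer of $\F$.

\emph{Step 1: Approximation.} To prove \eqref{oscest}, rescale $B_\rr$ to $B_1$ and subtract a constant, so that $|u|\le T$ in $B_1$. It suffices to bound $|Du|$ near an arbitrary point $x_0\in B_{1/2}$. With $R_0$ from Lemma \ref{ref}, we rescale once more, taking $B_{R_0}(x_0)$ to $B_1$. Now $u$ is a minimizer in a neighbourhood of $\bar B_2$, with $|u|\le T/R_0$. We also have a solution $v_0$ in $B_1$, common to all the $F_j$, with $|v_0|\le1$ and $|Dv_0|\le1$.

Let $g_i$ be given by Proposition \ref{nogap} for $w=u$, $B=B_1$ and $B'=B_2$. Put $j_i:=i+\|Dg_i\|_{L^\infty(B_1)}$, and let $u_i\in g_i+W^{1,p}_0(B_1)$ be the solution for $F_{j_i}$. By minimality and Lemma \ref{trunc},
\begin{equation}\label{energy}
\int_{B_1}|Du_i|^p\dx\le\int_{B_1}F_{j_i}(x,Du_i)\dx\le\F(g_i,B_1)\longrightarrow\F(u,B_1).
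\end{equation}
By \eqref{comp}, $|u_i-v_0|\le T/R_0+1$. The $F_j$ satisfy \eqref{ass} uniformly in $j$. Hence Proposition \ref{cont} gives
\begin{equation}\label{unif}
|Du_i|\le K_*\quad\text{in }B_{R_*},
\end{equation}
with $K_*,R_*$ depending only on $\data$ and $T$, and with $K_*=cT^b$ if \eqref{G} is strict.

\emph{Step 2: Passage to the limit.} Along a subsequence, $u_i\rightharpoonup\tilde u\in u+W^{1,p}_0(B_1)$ in $W^{1,p}(B_1)$. If $j_i\ge k$, the convexity and non-negativity of $F_{j_i}$ give
\[
\int_{B_1}F_{j_i}(x,Du_i)\dx\ge\int_{B_1\cap\{|D\tilde u|\le k\}}\big[F(x,D\tilde u)+A(x,D\tilde u)\cdot(Du_i-D\tilde u)\big]\dx .
\]
Let $i\to\infty$ and then $k\to\infty$. By \eqref{energy}, $\F(\tilde u,B_1)\le\F(u,B_1)$. The minimality of $u$ and strict convexity force $\tilde u=u$. Thus \eqref{unif} holds for $u$, and \eqref{oscest} is proved.

\emph{Step 3: Gradient H\"older continuity.} We now know that $u$ is locally Lipschitz, so it solves \eqref{EL}. On a ball $B\Subset\Omega$ it is then a solution for the standard integrand $F_j$, with $j:=1+\|Du\|_{L^\infty(B)}$. Lemma \ref{classical} gives the first two points of Theorem \ref{main}. It also shows that the H\"older exponent and seminorm of $Du$ on the half ball are controlled by $\data$, the radius of $B$ and $\|Du\|_{L^\infty(B)}$.\qed

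\section{Proof of Theorem \ref{main}}

\subsection{Local boundedness (after Hirsch \& Sch\"affner)}
The next result and its method are from \cite{HS}, where a doubling condition is imposed on $F$. We include a proof that does not need this condition.

\begin{proposition}\label{hs}
Assume \eqref{B} and \eqref{ass}. Then every minimizer $u$ of $\F$ is locally bounded. If \eqref{B} is strict, then
\[
\osc_{B_{\rr/2}}u\le c\rr\big(\rr^{-n}\F(u,B_\rr)+1\big)^b\qquad\text{for all }B_\rr\Subset\Omega,\ \rr\le1 .
\]
\end{proposition}

\begin{proof}
We may assume that $B_\rr=B_1$ and that $u$ has zero mean there. It suffices to bound $u$ from above, since the same argument applies to $-u$. Put
\[
J(k,r):=\int_{B_r}\big[(u-k)_+^p+|D(u-k)_+|^p\big]\dx,\qquad\chi:=\min\Big\{\frac qp,\frac n{n-1}\Big\}>1 .
\]
Fix a finite $q_1\ge q$ with $1/p-1/q_1\le1/(n-1)$, taking $q_1>q$ if \eqref{B} is strict.

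Let $1/2\le\rr_1<\rr_2\le1$, $\ell:=\rr_2-\rr_1$ and $k<l$, and abbreviate $J:=J(k,\rr_2)$. Let $I$ be the set of radii $r\in(\rr_1,\rr_2)$ for which the integral of $(u-k)_+^p+|D(u-k)_+|^p$ over $\partial B_r$ is at most $2J/\ell$. Then $|I|\ge\ell/2$. The function $\eta(x):=|I\cap(|x|,\infty)|/|I|$ is a cut-off between $B_{\rr_1}$ and $B_{\rr_2}$, with $|D\eta|\le(2/\ell)\mathbf 1_{\{|x|\in I\}}$. Put $w:=(u-l)_+$. The Sobolev inequality on the spheres $\partial B_r$, $r\in I$, gives
\[
\int_{B_{\rr_2}}w^q|D\eta|^q\dx\le\frac{c(l-k)^{q-q_1}}{\ell^q}\int_{\{|x|\in I\}}(u-k)_+^{q_1}\dx\le c\ell^{-b}(l-k)^{q-q_1}J^{q_1/p}.
\]
Compare $u$ with $u-\eta^qw$. On $\{u>l,\ \eta>0\}$ the gradient of this competitor is the convex combination $(1-\eta^q)Du+\eta^q(-qwD\eta/\eta)$. Minimality, convexity and \eqref{S1} give
\[
\int_{B_{\rr_1}}|Dw|^p\dx\le\int_{\{u>l\}}\eta^qF(x,Du)\dx\le c|B_{\rr_2}\cap\{u>l\}|+c\int_{B_{\rr_2}}w^q|D\eta|^q\dx .
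\]
We estimate $|B_{\rr_2}\cap\{u>l\}|$ and $\int_{B_{\rr_2}}w^p\dx$ by Chebyshev's inequality and the embedding $W^{1,p}\subset L^{p\chi}$. Altogether,
\begin{equation}\label{dg}
J(l,\rr_1)\le c\big[(l-k)^{-p\chi}+(l-k)^{p-p\chi}\big]J^\chi+c\ell^{-b}(l-k)^{q-q_1}J^{q_1/p}.
\end{equation}
Set $J_i:=J(l+1-2^{-i},2^{-1}+2^{-i-2})$ for $i\ge0$. This sequence is non-increasing. If $J_0\le1$, then \eqref{dg} gives $J_{i+1}\le c2^{bi}J_i^\chi$. Hence there is $\eps_1=\eps_1(\data)>0$ such that $J_0\le\eps_1$ implies $J_i\to0$. In other words,
\[
J(l,3/4)\le\eps_1\qquad\Longrightarrow\qquad u\le l+1\ \text{ in }B_{1/2}.
\]
Since $J(l,3/4)\to0$ as $l\to\infty$, the function $u$ is bounded above in $B_{1/2}$. If $q_1>q$, use \eqref{dg} with $k=0$, $\rr_1=3/4$ and $\rr_2=1$. It shows that $l=c(1+J(0,1))^b$ is large enough. Finally, $J(0,1)\le c\F(u,B_1)$ by Poincar\'e's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{main} completed}
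By Corollary \ref{same}, the two functionals have the same minimizers. These are locally bounded by Proposition \ref{hs}, so Theorem \ref{bounded} gives the first two points. If \eqref{G} and \eqref{B} are strict, apply \eqref{oscest} on $B_{\rr/2}$ with $T=c(\rr^{-n}\F(u,B_\rr)+1)^b$. This is \eqref{poly} with $B_{\rr/4}$ on the left-hand side. Using it on the balls $B_{\rr/2}(x)$, $x\in B_{\rr/2}$, we obtain \eqref{poly}.\qed

\section{Proof of Theorem \ref{sharp}}

We write $x=(x',x_n)$ and $c_p:=\max\{1,1/(p(p-1))\}$. Then $c_p|z|^p$ satisfies the lower bounds in \eqref{ass} with $\mu=0$.

\subsection{Failure of \eqref{G} (after Balci, Diening \& Surnachev)}
The geometry is that of \cite{BDS}. We replace their separating vector field by a family of curves, which gives the failure of local Lipschitz continuity directly.

For an integer $k\ge1$ and $0<s<k$, a product of Cantor sets provides a compact subset $\mathcal C$ of the closed unit ball of $\R^k$ and a probability measure $\nu$ on $\mathcal C$ such that, with $\dd:=\dist(\cdot,\mathcal C)$,
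\[
\nu(B_r(y))\le Cr^s,\qquad|\{\dd\le r\}|\le Cr^{k-s}\qquad\text{for }y\in\R^k,\ 0<r\le8n .
\]
In particular, $\dd^{-\beta}\in L^1_\loc(\R^k)$ for $\beta<k-s$. Let $\Pi(t):=\max\{-1,\min\{t,1\}\}$. We now define a function $u_*$, a coefficient $0\le a\in C^{0,\alpha}(\bar\Omega)$, and random curves $t\mapsto(X_t,t)$, $|t|\le4$. Below, $Y$ is uniformly distributed in the ball $B_{1/2}$ of $\R^{n-1}$, and $\pi(\cdot,t)$ is the density of $X_t$, which exists for a.e.\ $t$.

\emph{Case $p<n$.} Since $q>p+\alpha$, we can take $k=n-1$ and $(n+\alpha-q)_+<s<n-p$. Let $Z$ have law $\nu$ and be independent of $Y$. Set
\[
u_*(x):=\Pi\Big(\frac{x_n}{\dd(x')}\Big),\qquad a(x):=(|x_n|-\dd(x'))_+^\alpha,\qquad X_t:=Z+|t|Y .
\]
Then $|Du_*|\le2\dd(x')^{-1}\mathbf 1_{\{|x_n|\le\dd(x')\}}$. This is in $L^p(\Omega)$ because $p-1<n-1-s$. Where $\pi>0$ we have $\dd(x')\le|x_n|/2$ and $\pi\le C|x_n|^{s+1-n}$. Hence $\pi/a\le C|x_n|^{s+1-n-\alpha}$ there. Note that $n-1+\alpha-s<q-1$.

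\emph{Case $p\ge n$.} Since \eqref{G} fails, we can take $k=1$ and $s\in(0,1)$ with
\[
\frac{n-1+\alpha}{q-1}<1-s<\frac{n-1}{p-1}.
\]
Set
\[
u_*(x):=\int\Pi\Big(\frac{x_n-y}{|x'|}\Big)\,{\rm d}\nu(y),\qquad a(x):=(\dd(x_n)-|x'|)_+^\alpha,\qquad X_t:=\dd(t)Y .
\]
Then $|Du_*|\le C|x'|^{s-1}\mathbf 1_{\{\dd(x_n)\le|x'|\}}$. This is in $L^p(\Omega)$ because $(1-s)(p-1)<n-1$. Where $\pi>0$ we have $|x'|\le\dd(x_n)/2$, and hence $\pi/a\le C\dd(x_n)^{1-n-\alpha}$.

\emph{Conclusion in both cases.} The function $u_*$ is bounded, and it is locally Lipschitz outside a closed $\mathcal H^{n-1}$-null set. Thus $u_*\in W^{1,p}(\Omega)$. Also $a|Du_*|=0$ a.e. The curves have speed at most $2$. They run inside $\Omega$ from the bottom face to the top face, and $u_*$ equals $-1$ near their initial points and $1$ near their final points. Since $\int\pi(x',t)\,{\rm d}x'=1$, the bounds on $\pi/a$ and the choice of $s$ give
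\begin{equation}\label{mod}
\int_{\{\pi>0\}}\pi\,(\pi/a)^{1/(q-1)}\dx<\infty .
\end{equation}
Let $F(x,z):=c_p(|z|^p+a(x)|z|^q)$. For $\lambda>0$, let $u$ minimize $\F(\cdot,\Omega)$ in $\lambda u_*+W^{1,p}_0(\Omega)$. By truncation $|u|\le\lambda$. Moreover, $\F(u,\Omega)\le\F(\lambda u_*,\Omega)=C\lambda^p$.

Suppose that $u$ is locally Lipschitz. Near $t=\pm4$, and for fixed $Z$ in the first case, the map $(Y,t)\mapsto(X_t,t)$ is bi-Lipschitz. So $u$ attains its boundary values $\pm\lambda$ along almost every curve. Integrate along the curves, take the expectation, and use H\"older's inequality with \eqref{mod}. We get
\[
\lambda\le\int_\Omega|Du|\,\pi\dx\le C\Big(\int_\Omega a|Du|^q\dx\Big)^{1/q}\le C\lambda^{p/q},
\]
with $C$ independent of $\lambda$. This is false for large $\lambda$.

\subsection{Failure of \eqref{B}}
We use an anisotropic integrand of the type in \cite{Gia,Mar}:
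\[
F(z):=c_p|z|^p+\Theta(z_n),\qquad\Theta(t):=\begin{cases}|t|^q&\text{if }q\ge2\\(1+t^2)^{q/2}-1&\text{if }q<2 .\end{cases}
\]
It satisfies \eqref{ass}, and $\Theta(t)\ge|t|^q-1$. Let $g(x):=|x'|^{-(n-1)/q}$. The failure of \eqref{B} means that $p(1+(n-1)/q)<n-1$. Hence $g\in W^{1,p}(\Omega)$, and $\F(g,\Omega)<\infty$ because $\partial_ng=0$. Let $u$ minimize $\F(\cdot,\Omega)$ in $g+W^{1,p}_0(\Omega)$. Then $\partial_n(u-g)=\partial_nu\in L^q(\Omega)$. Poincar\'e's inequality on vertical lines gives $u-g\in L^q(\Omega)$. But $g\notin L^q_\loc(\Omega)$, so $u\notin L^q_\loc(\Omega)$. In particular $u$ is not locally bounded.\qed

\begin{remark}\label{last}
The first example always satisfies the hypotheses of \cite{DM25}, and the second does when $q\ge2$. In that narrower class, therefore, Theorem \ref{bounded} is optimal for all exponents, and Corollary \ref{iff} holds whenever $q\ge2$ or $n\le3$. For $q<2$ the second example uses the weaker bound \eqref{ass}$_4$. We do not determine for which $q<2$ violating \eqref{B} the stronger Hessian bound of \cite{DM25} forces minima to be locally bounded. In the autonomous case it does so for $q/p<1+2/(n-1)$, by \cite{BS}. Whenever it does and \eqref{G} holds, Theorem \ref{bounded} supplies the Schauder theory.
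\end{remark}

\end{document}
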